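\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[1]{|\!|\!|#1|\!|\!|}

\title{\bf Log-Harnack Inequality with Optimal Rate for the Navier--Stokes
Equation with Finitely Many Forced Modes and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

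\begin{abstract}
For the Navier--Stokes equation on the two-dimensional torus, with white noise on a
finite symmetric set of Fourier modes, the log-Harnack inequality is shown to hold
exactly when these modes generate $\Z^2$ and do not all have the same length. In that
case, for every viscosity, the transition probabilities satisfy
$$\Ent\big(P_t(x,\cdot)\,|\,P_t(y,\cdot)\big)\le \|x-y\|^2
\exp\Big[C\Big(1+\frac{\log^2(1+t^{-1})}{t}+\|x\|^{3/2}+\|y\|^{3/2}\Big)\Big]$$
for all $t>0$ and all initial vorticities $x,y\in L^2$. The order $t^{-1}\log^2 t$ of the
exponent is optimal as $t\to0$. An entropy-cost inequality and exponential convergence
in relative entropy are derived.
\end{abstract}

\section{Introduction}

Let $\HH$ be the space of real square-integrable functions of mean zero on
$(\R/2\pi\Z)^2$, with the norm $\|\cdot\|$ given by the normalized Lebesgue measure.
Let $\cZ=-\cZ$ be a finite non-empty subset of $\Z^2\setminus\{0\}$. For each pair
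$\pm k\in\cZ$ take non-zero multiples of $\cos(k\cdot\theta)$ and $\sin(k\cdot\theta)$,
list these functions as $g_1,\dots,g_d$, and put $Qa=\sum_i a_ig_i$ for $a\in\R^d$.
We consider the vorticity equation
\begin{equation}\label{NS}
\dd X_t=\{\nu\Delta X_t+B(X_t,X_t)\}\dd t+Q\,\dd W_t,\qquad
B(u,v)=-(\nabla^\perp\Delta^{-1}u)\cdot\nabla v,
\end{equation}
where $\nu>0$ and $W$ is a Brownian motion in $\R^d$. For $x\in\HH$ and any continuous
path $\omega$ with $\omega_0=0$ in place of $W$, there is a unique solution
$S_t(x,\omega)$, and it is continuous in $(t,x,\omega)$; see \cite{KS}. Let $P_t$ be the
associated Markov semigroup. We ask whether it satisfies a log-Harnack inequality
\begin{equation}\label{LH}
P_t(\log f)(x)\le\log P_tf(y)+\Phi_t(x,y),\qquad t>0,\ x,y\in\HH,
\end{equation}
for all bounded measurable $f\ge1$, with a finite function $\Phi_t$.

On manifolds, an inequality of this form appears in \cite{BGL}. Wang \cite{W} showed that
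it characterizes a lower curvature bound together with convexity of the boundary. He
also showed that for any Markov kernel it amounts to a bound on the relative entropy of
two transition probabilities. Here $\Ent(\mu_1|\mu_2)=\mu_1(\log h)$ if $\mu_1=h\mu_2$, and
$\Ent(\mu_1|\mu_2)=\infty$ if there is no such density. The inequality was then proved for
many stochastic PDEs with non-degenerate noise, including the Burgers and
hyperdissipative Navier--Stokes equations \cite{RW,WWX,WX}, and for degenerate systems of
kinetic type \cite{GW}.

Xu \cite{X} raised the problem for degenerate noise, with \eqref{NS} as his example. He
considered \eqref{LH} out of reach for highly degenerate systems, and proved instead a
version with an additional term $\delta(t)C(x,y)\|\nabla\log f\|_\infty$, where
$\delta(t)\to0$ as $t\to\infty$. His result requires a lower bound on $\nu$ and noise on
all sufficiently low modes; see \cite{M} for a later result of the same kind. Under
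condition (1) below, Hairer and Mattingly \cite{HM06,HM08,HM11} obtained an asymptotic
gradient estimate and a spectral gap in a Wasserstein distance. None of these estimates
shows that the relative entropy is finite. Our first result settles the problem for
\eqref{NS}. Put
$$\Theta(t)=1+t^{-1}\log^2(1+t^{-1}),\qquad
U=U(t,x,y)=\Theta(t)+\|x\|^{3/2}+\|y\|^{3/2}.$$

\begin{thm}\label{T1}
For every $\nu>0$, conditions $(1)$--$(4)$ are equivalent.
\begin{enumerate}
\item[$(1)$] $\cZ$ generates the group $\Z^2$ and contains two vectors of different lengths.
\item[$(2)$] For some $C>0$, \eqref{LH} holds with $\Phi_t(x,y)=\e^{CU(t,x,y)}\|x-y\|^2$.
\item[$(3)$] For some $C>0$,
\begin{equation}\label{EI}
\Ent\big(P_t(x,\cdot)|P_t(y,\cdot)\big)\le \e^{CU(t,x,y)}\|x-y\|^2,
\qquad t>0,\ x,y\in\HH.
\end{equation}
\item[$(4)$] $\Ent(P_t(x,\cdot)|P_t(y,\cdot))<\infty$ for all $t>0$ and $x,y\in\HH$.
\end{enumerate}
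\end{thm}

Four Brownian motions are enough: take $\cZ=\{\pm(1,0),\pm(1,1)\}$. In the elliptic
setting of \cite{W}, the coefficient of the squared distance has order $1/t$. The much
faster growth in \eqref{EI} is the true one, logarithm included.

\begin{thm}\label{T2}
There are $c,t_0>0$ such that for each $t\in(0,t_0]$ some $y\in\HH$ with $0<\|y\|\le1$
satisfies
$$\Ent\big(P_t(0,\cdot)|P_t(y,\cdot)\big)\ge \e^{c\Theta(t)}\|y\|^2.$$
\end{thm}

We do not claim that the power $3/2$ in $U$ is optimal. Xu also asked about the stronger
Harnack inequality with a power. We obtain it only up to a remainder
(Proposition \ref{global}), and that question remains open.

The proof uses the entropy duality and a discrete form of the interpolation in
\cite[Sections 2 and 5]{W}. There, $\log P_{t-s}f$ is
followed along a curve that closes the gap between the two starting points, and the
speed of the curve is chosen last. Our curve is random. We show that cancelling
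frequencies up to $N$ costs $N^{CN}$, while viscosity damps the other frequencies at rate
$\nu N^2$. The maximum of $N\log N-tN^2$ has order $\Theta(t)$, which explains the rate.
With a small probability the gap fails to close. This event cannot be discarded, since an
arbitrarily small singular part makes the entropy infinite. We control it by a second
coupling, which reduces the gap to $\ve$ at a cost polynomial in $1/\ve$ and so bounds
the tail of the log-likelihood ratio.

Several other ideas are borrowed. Alternating control and dissipation is the method of
Lebeau and Robbiano \cite{LR}; for recent links between controllability and smoothing of
Markov semigroups see \cite{LX1,LX2}. Bounds for the Malliavin matrix on a cone and its
regularized inverse come from \cite{MP,HM06,HM11}, although we need the dependence on $N$
and obtain it by a different argument. Couplings by finite-dimensional transformations
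of the noise are used in \cite{S}, and Harnack inequalities by change of measure go back
to \cite{ATW}. Proposition \ref{shift} is a quantitative form of the controllability
theorem of \cite{AS}, proved by Coron's return method \cite{C} in the spirit of \cite{N}.

Section 2 contains two general entropy estimates, and Section 3 quantifies how the noise
reaches the unforced modes. Theorems \ref{T1} and \ref{T2} are proved in Sections 4
and 5, and the applications are given in Section 6. Routine estimates for \eqref{NS} are
left to the Appendix. Constants $C,c>0$ may change from line to line. Unless otherwise
indicated, they and the meaning of ``large'' depend only on $\nu$ and $Q$.

\section{Some properties of relative entropy}

We use the following duality (see \cite[Proposition 2.4]{W}): $\Ent(\mu_1|\mu_2)\le a$ if
and only if
\begin{equation}\label{dual}
\mu_1(\log f)\le\log\mu_2(f)+a
\end{equation}
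for all bounded measurable $f\ge1$. By approximation in $L^1(\mu_1+\mu_2)$, continuous $f$
suffice. The first proposition is a discrete form of the interpolation in
\cite[Section 5]{W}.

\begin{prp}\label{chain}
Let $0=t_0\le t_1\le\cdots\uparrow t$. Let $(Y_n)$ be an $\HH$-valued sequence adapted to
a filtration $(\mathcal F_n)$, with $Y_0=y$, converging a.s.\ to a variable with law
$\mu'$. Assume that, given $\mathcal F_n$, the law of $Y_{n+1}$ has a density $D_n$ with
respect to $P_{t_{n+1}-t_n}(Y_n,\cdot)$, and that $|D_n-1|\le\beta_n$, where $\beta_n$ is
$\mathcal F_n$-measurable and $\sum_n\|\beta_n\|_{L^\infty}\le1/2$. Then
$$\mu'\le2P_t(y,\cdot),\qquad \Ent(\mu'|P_t(y,\cdot))\le\sum_n\E\beta_n^2.$$
\end{prp}

\begin{proof}
For bounded continuous $f\ge0$ put $f_n=P_{t-t_n}f(Y_n)$. Then $f_0=P_tf(y)$ and
$f_n\to f(\lim Y_n)$ a.s. The first assertion follows from
$\E f_{n+1}\le(1+\|\beta_n\|_{L^\infty})\E f_n$. Since $s\log s\le(s-1)+(s-1)^2$, the entropy
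of $D_n$ is at most $\beta_n^2$. So for $f\ge1$, \eqref{dual} gives
$$\E(\log f_{n+1}|\mathcal F_n)\le\log f_n+\beta_n^2.$$
Take expectations, sum over $n$, and use \eqref{dual} in the other direction.
\end{proof}

The second proposition transfers an entropy bound from $\mu'$ to a nearby measure.

\begin{prp}\label{upgrade}
Let $\mu_1,\mu_2,\mu'$ be probability measures with $\mu'\le2\mu_2$, and put
$\ve=\sup_A|\mu_1(A)-\mu'(A)|$. Assume that for some $a,\ell_0\ge1$ and all measurable $A$,
\begin{equation}\label{HR}
\mu_1(A)\le\exp[\e^{a\ell}]\,\mu_2(A)^{1/2}+\e^{-\ell^{4/3}},\qquad \ell\ge\ell_0.
\end{equation}
Then $\Ent(\mu_1|\mu_2)\le\Ent(\mu'|\mu_2)+C_a\e^{a\ell_0}\sqrt\ve$, where $C_a$ depends
only on $a$.
\end{prp}

\begin{proof}
Letting $\ell\to\infty$ on a $\mu_2$-null set shows that $\mu_1=h\mu_2$ for some $h$.
The set $\{\log h>4\e^{a\ell}\}$ has $\mu_2$-measure at most $\exp[-4\e^{a\ell}]$, so by
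\eqref{HR} its $\mu_1$-measure is at most $2\e^{-\ell^{4/3}}$ for $\ell\ge\ell_0$.
Integration in $\ell$ gives
\begin{equation}\label{logmom}
\mu_1\big((\log^+h)^2\big)\le C_a\e^{2a\ell_0}.
\end{equation}
Write $\mu'=h'\mu_2$ and $\varphi(s)=s\log s-s+1\ge0$. Since $\varphi$ is
$\frac12$-H\"older on $[0,4]$,
$$\mu_2\big(\varphi(h)1_{\{h\le4\}}\big)\le\mu_2(\varphi(h'))+C\mu_2(|h-h'|^{1/2})
\le\Ent(\mu'|\mu_2)+C\sqrt\ve.$$
On $\{h>4\}$ we have $h'\le h/2$, whence $\mu_1(h>4)\le2\ve$. Also $\varphi(h)\le h\log h$
there. The Cauchy--Schwarz inequality and \eqref{logmom} therefore bound
$\mu_2(\varphi(h)1_{\{h>4\}})$ by $C_a\e^{a\ell_0}\sqrt\ve$.
\end{proof}

\section{Spreading of the noise}

In this section we assume (1) of Theorem \ref{T1}. Let $e_k(\theta)=\e^{\mathrm ik\cdot\theta}$,
let $\pi_r$ be the projection onto frequencies $|k|\le r$, and put
$$\HH_r=\pi_r\HH,\qquad \|x\|_\sigma^2=\sum_k\e^{2\sigma|k|}|\hat x_k|^2,\qquad
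r_0=\max_{k\in\cZ}|k|.$$
Write $\tilde B(u,v)=B(u,v)+B(v,u)$, and note that $B(g_i,g_i)=0$. For a path,
$\|\cdot\|_\infty$ is the supremum over its interval of definition. Throughout, $N$ is a
large integer and
$$L=N^3,\qquad T=N^{-9},\qquad \alpha=\tfrac1{50},\qquad
\tau=N^{-2}\max\{1,\nu^{-1}\log 50\}.$$
On $\HH_L$, whose dimension is at most $9N^6$, define
$F(u)=\nu\Delta u+\pi_LB(u,u)$ and $B_i=\pi_L\tilde B(g_i,\cdot)$. By \eqref{Bneg} in the
Appendix, also for complex arguments,
\begin{equation}\label{Fb}
\|\pi_LB(u,v)\|\le CN^{18/5}\|u\|\|v\|;\qquad
\|F(u)\|+\|DF(u)\|\le N^8\ \text{ if }\|u\|\le4N.
\end{equation}

\begin{lem}\label{word}
There is a constant $a_0$ such that, for large $N$ and any $\phi\in\HH_L$ with
$\|\pi_N\phi\|\ge N^{-2}$, one can find $m\le a_0N$ and indices $i_0,\dots,i_m$ with
$$|\ip{B_{i_1}\cdots B_{i_m}g_{i_0}}{\phi}|\ge\e^{-CN}.$$
\end{lem}

\begin{proof}
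We have $\tilde B(e_j,e_k)=(j^\perp\cdot k)(|k|^{-2}-|j|^{-2})e_{j+k}$. Call $k\to k+j$ a
\emph{move} if $j\in\cZ$, $k$ is not parallel to $j$, and $|k|\ne|j|$. The modulus of the
coefficient is bounded below over all moves. We claim that each $k\ne0$ is reached from
$\cZ$ in at most $C|k|$ moves.

By (1) there are non-parallel $j,j'\in\cZ$ with $|j|>|j'|$, and by symmetry we may take
$j\cdot j'\ge0$. The moves $j\to j+j'\to j+2j'\to\cdots$ leave every bounded set.
Next, if $|k|>3r_0$ and $j\in\cZ$, then $k+j$ is reached from $k$ in at most three moves.
Indeed, when $k$ is parallel to $j$ we pass through $k+j'$ and $k+j'+j$, with $j'\in\cZ$
not parallel to $j$. As $\cZ$ generates $\Z^2$, every nearest-neighbour step outside a
fixed large square takes a bounded number of moves. This proves the claim outside the
square. For $k\ne0$ inside it, take $j\in\cZ$ not parallel to $k$ with $j\cdot k\ge0$.
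Then $k+nj\to k+(n-1)j$ is a move for every $n\ge1$, and the claim follows.

Each $e_j$ with $j\in\cZ$ is a complex combination of two of the $g_i$. Hence, for
$|k|\le N$, $e_k$ is a combination of vectors $B_{i_1}\cdots B_{i_m}g_{i_0}$ with
$m\le a_0N$ and coefficients of total modulus at most $\e^{CN}$. The projections $\pi_L$
have no effect here, because $r_0(m+1)\le L$. Finally, $|\hat\phi_k|\ge N^{-3}/3$ for some
$|k|\le N$.
\end{proof}

We shall use the Carbery--Wright inequality \cite[Theorem 8]{CW}: if $p\ne0$ is a real
polynomial of degree at most $k$ in a standard Gaussian vector of any dimension, then
$\PP(|p|\le s^k\|p\|_{L^2})\le Cks$ for all $s>0$, with an absolute constant $C$.

\begin{lem}\label{anti}
Let $a\ge1$ be an integer and let $N$ be large, depending on $a$. Let $G$ be a function
of at most $aN$ variables, holomorphic near the polydisc $\{\max_p|\xi_p|\le N^6\}$,
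bounded by $a$ on it, and real at real points. Assume that some Taylor coefficient of $G$
at $0$, of order at most $aN$, has modulus at least $N^{-aN}$. Then for a standard
Gaussian vector $\xi$,
$$\PP\big(\max_p|\xi_p|\le N,\ |G(\xi)|\ge N^{-5aN}\big)\ge\tfrac34.$$
\end{lem}

\begin{proof}
Let $m$ be the number of variables, $k=aN$, and $G_k$ the Taylor polynomial of degree $k$.
Expand $G_k$ in the orthonormal Hermite basis $H_\beta/\sqrt{\beta!}$, $|\beta|\le k$.
The coefficients of $H_\beta$ have modulus at most $\beta!$. So every coefficient of $G_k$
has modulus at most
$$\Big\{k!\binom{m+k}{k}\Big\}^{1/2}\|G_k\|_{L^2}\le(2k)^{k/2}\|G_k\|_{L^2},$$
and hence $\|G_k\|_{L^2}\ge N^{-2k}$. The Carbery--Wright inequality with $s=N^{-2}$ gives
$\PP(|G_k|\le N^{-4k})\le Ca/N$. If $\max_p|\xi_p|\le N$, Cauchy's estimate for
$z\mapsto G(z\xi)$ on $|z|\le N^5$ yields
$|G(\xi)-G_k(\xi)|\le a\sum_{j>k}N^{-5j}\le N^{-5k}$. Since
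$\PP(\max_p|\xi_p|>N)\to0$, the lemma follows.
\end{proof}

For $x\in\HH_L$ consider the Galerkin system and the inverse $K_s$ of its Jacobian:
\begin{equation}\label{Gal}
u_s=x+\int_0^sF(u_r)\,\dd r+Q\omega_s,\qquad \dot K_s=-K_s\,DF(u_s),\quad K_0=I.
\end{equation}
Real solutions are global by the energy estimate. Probabilities refer to $\omega=W$.

\begin{lem}\label{one}
There is an integer $a_1\ge1$ such that the following holds with $\delta=N^{-a_1N}$.
If $N$ is large and $x,\phi\in\HH_L$ satisfy $\|x\|\le2N$, $\|\phi\|\le2$ and
$\|\pi_N\phi\|\ge N^{-2}$, then
$$\PP\Big(\max_i\sup_{s\le N^{-20}}|\ip{K_sg_i}{\phi}|\ge\delta\Big)\ge\frac12.$$
\end{lem}

\begin{proof}
Take $i_0,\dots,i_m$ from Lemma \ref{word}. For $1\le p\le m$ let $\chi_p$ be the tent
function on $[(p-1)/m,p/m]$ with slopes $\pm\sqrt m$. Its integral is
$\varsigma=m^{-3/2}/4$. (If $m=0$, the sums and products over $p$ are empty.) With
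$(\mathbf e_i)$ the standard basis of $\R^d$, a Brownian motion $b$ on $[0,1]$ decomposes as
$$b=b'+\sum_{p=1}^m\xi_p\chi_p\mathbf e_{i_p},$$
where the $\xi_p$ are independent standard Gaussian variables, independent of $b'$, and
$\|b'\|_\infty\le3\|b\|_\infty$.

Fix $b'$ with $\|b'\|_\infty\le N$. For complex $\ve,\zeta_1,\dots,\zeta_m$ put
$\gamma=\sum_p\zeta_p\chi_pg_{i_p}$. Writing $\bar z=z+\ve Qb'$, solve on $[0,1]$
\begin{equation}\label{resc}
\begin{aligned}
\dot z&=\ve^2F(\bar z)+\nu\Delta\gamma+\pi_L\tilde B(\gamma,\bar z),& z_0&=x,\\
\dot M&=-M\{\ve^2DF(\bar z)+\pi_L\tilde B(\gamma,\cdot)\},& M_0&=I.
\end{aligned}
\end{equation}
If $|\ve|,|\zeta_p|<2N^{-5}$, then by \eqref{Fb} we have $\|\dot z\|\le1$ and
$\|\dot M\|\le\|M\|$ as long as $\|\bar z\|\le4N$, hence on all of $[0,1]$. So
$\Psi(\ve,\zeta)=\ip{M_1g_{i_0}}{\phi}$ is holomorphic and bounded by $C$ on this
polydisc. At $\ve=0$ the second equation gives
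$$\Psi(0,\zeta)=\ip{\e^{-\varsigma\zeta_1B_{i_1}}\cdots\e^{-\varsigma\zeta_mB_{i_m}}g_{i_0}}{\phi}.$$
Define
$$G(\xi_0,\dots,\xi_m)=\Psi(\ve,\ve^3\xi_1,\dots,\ve^3\xi_m),\qquad \ve=N^{-11}\xi_0.$$
The monomial $\xi_0^{3m}\xi_1\cdots\xi_m$ in $G$ arises only from the monomial
$\zeta_1\cdots\zeta_m$ in $\Psi$. Its coefficient is therefore
$$(-\varsigma N^{-33})^m\ip{B_{i_1}\cdots B_{i_m}g_{i_0}}{\phi},$$
which does not depend on $x$ or $b'$ and has modulus at least $N^{-CN}$. Thus
Lemma \ref{anti} applies with a constant $a$, and we set $a_1=5a$.

Let $\xi_0$ be one more independent standard Gaussian variable. For large $N$, the event
that $\|b'\|_\infty\le N$, $\max_{0\le p\le m}|\xi_p|\le N$ and $|G|\ge\delta$ has
probability at least $2/3$. By Fubini's theorem its conditional probability is at least
$1/2$ for some fixed value of $\xi_0$ with $0<|\xi_0|\le N$. For this value,
$\ve^2\le N^{-20}$, and $\omega_{\ve^2s}:=\ve b_s$ defines a Brownian motion on
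$[0,\ve^2]$. With $\zeta_p=\ve^3\xi_p$ we have $\ve Qb=\ve Qb'+\ve^{-2}\gamma$. Moreover
$B(\gamma,\gamma)=0$, because at each time $\gamma$ is a multiple of a single $g_i$.
Comparing \eqref{resc} with \eqref{Gal}, we obtain
$u_{\ve^2s}=\bar z_s+\ve^{-2}\gamma_s$ and $K_{\ve^2s}=M_s$. So
$G=\ip{K_{\ve^2}g_{i_0}}{\phi}$ on the above event.
\end{proof}

Divide $[0,T]$ into $\delta^{-1}$ equal intervals. Let $E$ be the space of continuous
paths $v:[0,T]\to\R^d$ with $v_0=0$ that are affine on each interval, with norm
$|v|_E^2=\int_0^T|\dot v|^2\dd s$. Note that $\|v\|_\infty\le|v|_E$. The derivative of
$u_T$ with respect to $\omega$, restricted to $E$, is
$$\cA_\omega v=K_T^{-1}\int_0^TK_sQ\dot v_s\,\dd s.$$

\begin{prp}\label{obs}
Let $N$ be large and $x\in\HH_L$ with $\|x\|\le N$. With probability at least $1-\e^{-N^2}$,
\begin{equation}\label{cone}
\|\pi_N\phi\|^2\le\alpha^2\|\phi\|^2+\delta^{-4}|\cA_W^*\phi|_E^2
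\qquad\text{for all }\phi\in\HH_L.
\end{equation}
\end{prp}

\begin{proof}
Let $\Omega_s=\{\sup_{r\le s}|W_r|\le1\}$, so that $\PP(\Omega_T^c)\le C\e^{-cN^9}$.
By \eqref{Fb}, on $\Omega_s$ with $s\le T$ we have $\|u_s\|\le2N$ and
$\|K_s^{\pm1}-I\|\le2/N$. Put
$$\mathcal C=\{\psi\in\HH_L:\|\psi\|=1,\ \|\pi_N\psi\|\ge\alpha/2\},\qquad
\mathfrak m(\psi)=\max_i\sup_{s\le T}|\ip{K_sg_i}{\psi}|.$$
Fix $\psi\in\mathcal C$ and $s=jN^{-20}<T$, $j\ge0$ an integer. Then $K_{s+r}=K_sK'_r$,
where $K'$ belongs to the system restarted at time $s$. On $\Omega_s$, Lemma \ref{one}
applies conditionally on the past, with $u_s$ and $K_s^*\psi$ in place of $x$ and $\phi$.
Successive conditioning at these $N^{11}$ times gives
$$\PP(\Omega_T\cap\{\mathfrak m(\psi)<\delta\})\le2^{-N^{11}}.$$
The set $\mathcal C$ contains a $\delta^2$-net with at most
$(3\delta^{-2})^{9N^6}\le\e^{N^8}$ points, and $\mathfrak m$ is $C$-Lipschitz on
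$\Omega_T$. Hence, with probability at least $1-\e^{-N^2}$, $\Omega_T$ occurs and
$\mathfrak m\ge\delta/2$ on all of $\mathcal C$.

On this event it suffices to check \eqref{cone} when $\|\phi\|=1$ and
$\|\pi_N\phi\|\ge\alpha$. Let $\psi$ be the unit vector in the direction of
$(K_T^{-1})^*\phi$; it lies in $\mathcal C$. The functions $s\mapsto\ip{K_sg_i}{\psi}$ are
$CN^8$-Lipschitz, and the intervals defining $E$ have length $T\delta$. So for some $i$
and one such interval $J$, this function has constant sign and modulus at least $\delta/4$
on $J$. Testing with $\dot v=|J|^{-1/2}1_J\mathbf e_i$ gives
$|\cA_W^*\phi|_E\ge\delta\sqrt{T\delta}/8\ge\delta^2$.
\end{proof}

The last proposition will handle very small gaps. For large gaps we use a control that
is chosen without looking at the future noise.

\begin{prp}\label{shift}
For large $N$ there are $\kappa\in[N^{-CN},T]$ and paths $w^\phi:[0,\kappa]\to\R^d$,
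affine in $\phi\in\HH_N$ and starting at $0$, with the following property.
If $\|\phi\|\le2N$, then $\int_0^\kappa|\dot w^\phi|^2\dd s\le N^{CN}$, and for all
$\|y\|_{1/N}\le N$ and $\|\omega\|_\infty\le\kappa^{1/4}$,
$$\|S_\kappa(y,\omega+w^\phi)-y-\phi\|\le\alpha\|\phi\|+N^{-2N},\qquad
\|S_\kappa(y,\omega)-y\|\le N^{-2N}.$$
\end{prp}

\begin{proof}
(a) Let $\mathcal V\subset\HH_L$ be the compact set of all vectors
$$\pm\e^{\zeta_1B_{i_1}}\cdots\e^{\zeta_mB_{i_m}}g_{i_0},\qquad m\le a_0N,\quad
\zeta_p\in[-N^{-14},N^{-14}].$$
Let $\psi\in\HH_L$ be a unit vector with $\|\pi_N\psi\|\ge N^{-2}$. Apply Lemma \ref{anti}
to the inner product of $\psi$ with such a vector, with indices from Lemma \ref{word} and
$\zeta_p=N^{-15}\xi_p$, using the coefficient of $\xi_1\cdots\xi_m$. This gives
$\max_{b\in\mathcal V}\ip b\psi\ge N^{-CN}$. Consequently
$$\|\pi_N\psi\|\le N^{-2}\|\psi\|+N^{CN}\max_{b\in\mathcal V}\ip b\psi,\qquad\psi\in\HH_L.$$
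This is an inequality between support functions. It says that each unit vector of $\HH_N$
lies within $N^{-2}$ of $N^{CN}\mathrm{conv}\,\mathcal V$. Apply Carath\'eodory's theorem
to each of the at most $9N^2$ vectors of an orthonormal basis of $\HH_N$. We obtain at most
$CN^8$ vectors $b_l\in\mathcal V$ and linear forms $c_l$ on $\HH_N$, of norm at most
$N^{CN}$, such that
\begin{equation}\label{cara}
\Big\|\phi-\sum_lc_l(\phi)b_l\Big\|\le3N^{-1}\|\phi\|\le\alpha\|\phi\|,\qquad\phi\in\HH_N.
\end{equation}

(b) Consider on $[0,\kappa]$ the linear system
$$\dot z=\pi_L\tilde B(\Gamma,z)+Q\dot v,\qquad z_0=\pi_{L/2}y.$$
On a subinterval where $\dot v=0$ and $\Gamma$ is $g_i$ times a tent function of integral
$\zeta$, it acts as $\e^{\zeta B_i}$. On a subinterval where $\Gamma=0$, a constant $\dot v$
adds any prescribed multiple of $g_i$. If $b_l=\pm Pg_{i_0}$, with $P$ a product of
exponentials, we apply $P^{-1}$, add $\pm c_l(\phi)g_{i_0}$, and apply $P$. The net effect
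is translation by $c_l(\phi)b_l$. We do this for all $l$, using at most $CN^9$ equal
subintervals. Then $\Gamma$ does not depend on $\phi$, $v$ is linear in $\phi$,
$\Gamma_0=\Gamma_\kappa=0$, $B(\Gamma,\Gamma)=0$, and
$$z_\kappa=z_0+\sum_lc_l(\phi)b_l,\qquad \int_0^\kappa\|\Gamma\|\dd s\le CN^{-5},\qquad
\int_0^\kappa|\dot v|\dd s\le N^{CN}.$$
By \eqref{Fb}, the $j$-th term in the iterated-integral series for the propagator has norm
at most $1/j!$. It raises frequencies by at most $jr_0$. Thus, with constants independent
of $\kappa$,
\begin{equation}\label{ztail}
\|z_s\|\le N^{CN},\qquad
\|(I-\pi_{L-r_0})z_s\|\le N^{CN}\sum_{j\ge L/(4r_0)}\frac1{j!}\le\e^{-N^3}.
\end{equation}

(c) Since $Q$ is injective and its range is invariant under $\Delta$, we can define
$w=w^\phi$ by $Q\dot w=\dot\Gamma-\nu\Delta\Gamma+Q\dot v$. Put
$$Y=S(y,\omega+w),\qquad\bar z=z+Q\omega,\qquad\bar Y=\Gamma+\bar z,\qquad\rho=Y-\bar Y.$$
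Then $\dot\rho=\nu\Delta\rho+B(Y,\rho)+B(\rho,\bar Y)+\mathcal R$, where
$$\mathcal R=\nu\Delta\bar z+B(\bar z,\bar z)+\tilde B(\Gamma,Q\omega)
+(I-\pi_L)\tilde B(\Gamma,z).$$
By \eqref{ztail},
$$\int_0^\kappa\|\mathcal R\|\dd s\le\kappa N^{CN}+\kappa^{1/4}+\e^{-N^2},\qquad
\int_0^\kappa\|\nabla\bar Y\|_{L^\infty}\dd s\le CN^{-5}+\kappa N^{CN}.$$
Also $\|\rho_0\|=\|y-z_0\|\le N\e^{-N^2/2}$. As $\ip{B(Y,\rho)}{\rho}=0$, we have
$\frac{\dd}{\dd s}\|\rho\|\le\|\nabla\bar Y\|_{L^\infty}\|\rho\|+\|\mathcal R\|$.
Take $\kappa=N^{-aN}$ with a large constant $a$. Gronwall's lemma gives
$\|\rho_\kappa\|\le N^{-2N}/2$, and the first estimate follows from \eqref{cara}.
The same computation with $\Gamma=0$ and $v=0$ gives the second. Finally,
$|\dot w|\le\kappa^{-2}N^{CN}$, which bounds the cost.
\end{proof}

\section{Proof of Theorem \ref{T1}}

By \eqref{dual}, (2) and (3) are equivalent, and they imply (4). Suppose that (1) fails.
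If $\cZ$ generates a proper subgroup of $\Z^2$, let $\HH'$ consist of the functions with
frequencies in that subgroup. Otherwise all vectors of $\cZ$ have the same length; let
$\HH'$ then be the range of $Q$, on which $B(u,u)=0$. In both cases $\HH'$ is a proper
closed subspace and $P_t(0,\HH')=1$, as noted in \cite{HM06}. For $x\notin\HH'$, continuity
of paths gives $P_t(x,\HH')<1$ for small $t$. So (4) fails.

From now on we assume (1) and prove (3). Relative entropy does not increase under a Markov
kernel, so we may take $t\le1$. We write $X=S(x,W)$, and use the variable $\cE$ and the
constant $\eta$ of Proposition \ref{energy}. We first construct one step of the coupling.

\begin{lem}\label{step}
There is a constant $a_2\ge1$ with the following property. Let $N$ be large,
$s_N=2\tau+T$, and $\|x-y\|\le N^{-2a_2N}$. On $[0,s_N]$ there is a continuous path
$\tilde W$, depending measurably on $(x,y,W)$, such that the following hold with
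$Y=S(y,\tilde W)$.
\begin{enumerate}
\item[\rm(i)] The law of $\tilde W$ has a density $D$ with respect to Wiener measure.
Both $|D-1|$ and $\|\tilde W-W\|_\infty$ are at most $N^{a_2N}\|x-y\|$.
\item[\rm(ii)] $\|Y_{s_N}-X_{s_N}\|\le3\|x-y\|\exp[C\int_0^{s_N}\|\nabla X_s\|^{4/3}\dd s]$.
\item[\rm(iii)] There is an exceptional event, determined by $(x,W)$ and of probability at
most $\e^{-cN^2}$, outside which $\sup_{s\le s_N}\|X_s\|\le N^{3/4}$ implies
$\|Y_{s_N}-X_{s_N}\|\le\e^{-1}\|x-y\|$.
\end{enumerate}
\end{lem}

\begin{proof}
Split the interval into three phases, of lengths $\tau,T,\tau$. In the first and last,
$\tilde W$ has the same increments as $W$. Let $x'=X_\tau$, $\rho=Y_\tau-X_\tau$, and
$\omega_s=W_{\tau+s}-W_\tau$ for $s\le T$. In the middle phase we replace $\omega$ by
$\omega+v$. We take $v=0$ unless $\|x'\|_{1/N}\le N$ and $\|\rho\|\le2\|x-y\|$. If both
conditions hold, we take
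$$v=-\chi(\|\omega\|_\infty)\,\cA_\omega^*(\lambda+\cA_\omega\cA_\omega^*)^{-1}\pi_N\rho\in E,
\qquad\lambda=\alpha^2\delta^4.$$
Here $\chi(s)=\min\{1,(2-s)^+\}$, and $\cA_\omega$ refers to \eqref{Gal} started at
$\pi_Lx'$.

(i) Write $\omega=\xi+\omega^\perp$, where $\xi\in E$ is the piecewise affine interpolant.
Then $\xi$ is a standard Gaussian vector of $E$. It is independent of $\omega^\perp$ and of
the other two phases, and we condition on those. By Proposition \ref{short}(2), the map
$\xi\mapsto v$ has supremum and Lipschitz constant at most $N^{CN}\|x-y\|$, with $C$
independent of $a_2$. It vanishes unless $\|\xi\|_\infty\le2$, in which case
$|\xi|_E\le N^{CN}$. For large $a_2$ the Lipschitz constant is at most $1/2$, so
$\xi\mapsto\xi+v$ is a bi-Lipschitz bijection of $E$. By change of variables, its image
measure has density
$$\frac{\exp[\ip\xi v_E+\frac12|v|_E^2]}{\det(I+D_\xi v)}$$
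at $\xi+v$, with respect to the Gaussian measure. Since $\dim E=d/\delta$, the logarithm
of this expression has modulus at most $N^{CN}\|x-y\|$. This proves (i) for large $a_2$.

(ii) If $v=0$, use \eqref{lip}. Whenever $v$ is given by the displayed formula and
$\|\omega\|_\infty\le2$, put $R=\lambda(\lambda+\cA_\omega\cA_\omega^*)^{-1}$, so that
$0\le R\le I$. Since $|v|_E\le\lambda^{-1/2}\|\rho\|$, Proposition \ref{short}(2) shows,
for large $a_2$ and $N$, that the gap $\rho'=Y_{\tau+T}-X_{\tau+T}$ satisfies
\begin{equation}\label{gap}
\big\|\rho'-\e^{\nu T\Delta}\rho+\chi(\|\omega\|_\infty)(I-R)\pi_N\rho\big\|
\le2N^{-1}\|\rho\|.
\end{equation}
In particular $\|\rho'\|\le3\|\rho\|$. Use \eqref{lip} in the other two phases.

(iii) The exceptional event is that the increment path of $W$ in some phase has supremum
greater than $1$, or that $\|x'\|\le N$ and \eqref{cone} fails in the middle phase.
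Its probability is at most $\e^{-cN^2}$ by Proposition \ref{obs}. Suppose that it does not
occur and that $\sup_s\|X_s\|\le N^{3/4}$. By Proposition \ref{short}(1), both conditions
in the definition of $v$ hold, and $\chi=1$. Inequality \eqref{cone} reads
$\pi_N\le\alpha^2R^{-1}$, so
$\|\pi_NR\phi\|^2\le\alpha^2\ip{R\phi}{\phi}\le\alpha^2\|\phi\|^2$. Now \eqref{gap} gives
$$\|\pi_N\rho'\|\le(\nu TN^2+\alpha+2N^{-1})\|\rho\|\le2\alpha\|\rho\|.$$
By Proposition \ref{short}(1) in the last phase, the final gap is at most
$8\alpha\|\rho\|\le16\alpha\|x-y\|$, and $16\alpha<\e^{-1}$.
\end{proof}

To choose the schedule we use an elementary fact. For each $C_1>0$ there is $C_2>0$ such
that
\begin{equation}\label{time}
C_1\ell^{-1}\log^2\ell\le t\qquad\text{whenever }t\le1,\ \ell\ge C_2\Theta(t).
\end{equation}

\begin{prp}\label{local}
For $t\le1$ and $x,y\in\HH$ there is a probability measure $\mu'\le2P_t(y,\cdot)$ such
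that, with $\ve=\sup_A|P_t(x,A)-\mu'(A)|$,
\begin{equation}\label{loc1}
\Ent(\mu'|P_t(y,\cdot))+\sqrt\ve\le\e^{CU}\|x-y\|^2,
\end{equation}
\begin{equation}\label{loc2}
\ve\le\exp[\eta\|x\|^2-\ell^{7/5}]\qquad
\text{if }\ell\ge C\Theta(t)\text{ and }\|x-y\|\le\e^{-\ell}.
\end{equation}
\end{prp}

\begin{proof}
Let $N_n=\lfloor n/(2a_2\log n)\rfloor$. For large $n$ we have $N_n^{a_2N_n}\le\e^{n/2}$
and $s_{N_n}\le Cn^{-2}\log^2n$. By \eqref{time}, if $n_0=\lceil C\Theta(t)\rceil$ with $C$
large, then
$$t_n:=t-\sum_{j\ge n}s_{N_j}\ge0,\qquad n\ge n_0.$$
We build $\tilde W$ and $Y=S(y,\tilde W)$ inductively. Let $\tilde W=W$ up to time
$t_{n_0}$, and put $d_n=\|Y_{t_n}-X_{t_n}\|$. If $d_n\le\e^{-n}$, we use Lemma \ref{step}
on $[t_n,t_{n+1}]$, with $N=N_n$ and starting points $X_{t_n},Y_{t_n}$. Otherwise we keep
the increments of $W$ on this interval. The perturbations are summable, so $\tilde W$ and
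$Y$ extend continuously to $[0,t]$. Let $\mu'$ be the law of $Y_t$.
Proposition \ref{chain} applies with $\beta_n=\e^{n/2}\min\{d_n,\e^{-n}\}$ for $n\ge n_0$.
It gives $\mu'\le2P_t(y,\cdot)$ and bounds the entropy by $\sum_n\E\beta_n^2$.

Call step $n$ \emph{good} if $\cE\le N_n^{3/2}$ and the exceptional event of
Lemma \ref{step}(iii) does not occur in it. This notion depends only on $x$ and $W$.
Let $n_*$ be the least $n\ge n_0$ from which on all steps are good, and put
$$\Xi=\exp\Big[3n_*+C\int_0^t\|\nabla X_s\|^{4/3}\dd s\Big]\le\exp[3n_*+C\cE^{2/3}].$$
By \eqref{expmom}, step $n$ fails to be good with probability at most
$C\exp[\eta\|x\|^2-\eta N_n^{3/2}]$. As $N_n^{3/2}/n^{7/5}\to\infty$, summing over $n$ and
using \eqref{expmom} once more, we get
\begin{equation}\label{Xi}
\PP(\Xi>\e^\ell)\le\exp[\eta\|x\|^2-\ell^{7/5}],\qquad\ell\ge C\Theta(t).
\end{equation}
For $\ell\ge CU$ we have $\|x\|^2\le\ell^{4/3}$, and the right side is at most
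$\e^{-\ell^{4/3}}$. Hence $\E\,\Xi^4\le\e^{CU}$.

By \eqref{lip} and Lemma \ref{step}(ii), the bound
$d_n\le\Xi\e^{-n}\|x-y\|$ holds for $n_0\le n\le n_*$. If $\Xi\|x-y\|\le1$, then
Lemma \ref{step}(iii) extends it inductively to all $n$, so that $X_t=Y_t$. Whether or not
$\Xi\|x-y\|\le1$, it follows that $\beta_n\le\Xi\e^{-n/2}\|x-y\|$. Therefore
$$\Ent(\mu'|P_t(y,\cdot))\le\|x-y\|^2\,\E\,\Xi^2,\qquad
\ve\le\PP(\Xi\|x-y\|>1)\le\|x-y\|^4\,\E\,\Xi^4.$$
Together with \eqref{Xi}, this proves both assertions.
\end{proof}

It remains to deal with the mass $\ve$ that has not been coupled.

\begin{prp}\label{global}
For $t\le1$, $x,y\in\HH$, $\ell\ge CU$ and every Borel set $A\subset\HH$,
$$P_t(x,A)\le\exp[\e^{C\ell}]\,P_t(y,A)^{1/2}+\e^{-\ell^{4/3}}.$$
\end{prp}

\begin{proof}
Take $N=\lfloor\ell/\log\ell\rfloor$. Then $\|x\|,\|y\|\le\ell^{2/3}\le N^{3/4}/2$,
$N^N\le\e^\ell$, and $N^{-2N}\le\e^{-3\ell/2}$. We perform $\lceil2\ell\rceil$ rounds, each
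with three phases of lengths $\tau,\kappa,\tau$. By \eqref{time} their total length $t'$ is
at most $t/2$. Let $Y=S(y,W+w)$, where $\dot w$ vanishes in the first and last phase of
each round. In a middle phase we use the control $w^\phi$ of Proposition \ref{shift} with
$\phi=\pi_N(X-Y)$, provided that $\|X\|_{1/N},\|Y\|_{1/N}\le N$; all these quantities are
evaluated at the start of the phase. Otherwise we take $\dot w=0$. Thus $\dot w$ is adapted,
and $\int_0^{t'}|\dot w|^2\dd s\le\e^{C\ell}$ surely.

Let $\Omega'$ be the event that $\cE\le N^{3/2}$ and that the increment paths of $W$ are
bounded by $\kappa^{1/4}$ in all middle phases and by $1$ in all other phases. Then
$$\PP((\Omega')^c)\le C\e^{\eta\|x\|^2-\eta N^{3/2}}+C\ell\e^{-cN^2}
\le\tfrac12\e^{-\ell^{4/3}}.$$
On $\Omega'$, suppose that a round starts with a gap of norm $d_j\le N^{3/4}$.
By Proposition \ref{short}(1), the gap $\rho$ after the first phase has norm at most $2d_j$,
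and the control is switched on. By Proposition \ref{shift}, the gap $\rho'$ after the
middle phase satisfies
$$\|\rho'-(I-\pi_N)\rho\|\le\alpha\|\rho\|+2N^{-2N}.$$
In particular $\|Y\|\le4N^{3/4}$ at that time. Proposition \ref{short}(1) now gives
$$d_{j+1}\le10\alpha d_j+3N^{-2N}\le\e^{-1}d_j+3N^{-2N}.$$
By induction, on $\Omega'$ we have
$\|X_{t'}-Y_{t'}\|\le\e^{-2\ell}N^{3/4}+5N^{-2N}\le\e^{-\ell}$.

Let $f=P_{t-t'}1_A$. Since $\Theta(t-t')\le C\Theta(t)$, Proposition \ref{local} yields
$$f(X_{t'})\le2f(Y_{t'})+\exp[\eta\|X_{t'}\|^2-\ell^{7/5}]\qquad\text{on }\Omega'.$$
Taking expectations and using \eqref{expmom}, we obtain
$P_t(x,A)\le2\E f(Y_{t'})+\e^{-\ell^{4/3}}$. Finally, let
$D=\exp[-\int_0^{t'}\dot w\cdot\dd W-\frac12\int_0^{t'}|\dot w|^2\dd s]$. By Girsanov's
theorem $\E[Df(Y_{t'})]=P_t(y,A)$, while $\E D^{-1}\le\exp[\e^{C\ell}]$. As $0\le f\le1$,
the Cauchy--Schwarz inequality gives
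$\E f(Y_{t'})\le(\E D^{-1})^{1/2}P_t(y,A)^{1/2}$.
\end{proof}

Proposition \ref{global} is hypothesis \eqref{HR} for $\mu_1=P_t(x,\cdot)$ and
$\mu_2=P_t(y,\cdot)$, with $a=C$ and $\ell_0=CU$. Taking $\mu'$ from
Proposition \ref{local}, we conclude from Proposition \ref{upgrade} and \eqref{loc1} that
\eqref{EI} holds. This proves Theorem \ref{T1}.

\section{Proof of Theorem \ref{T2}}

We show that a tiny high-frequency initial datum can still be detected at time $t$.
Let $t$ be small and let $k\ge1$ be an integer to be chosen. Put
$$\sigma=\frac{\log(1/t)}{4r_0}\ge4,\qquad \ve=\e^{-\sigma k/4},\qquad
y=\sqrt2\,\ve\cos(k\theta_1).$$
Then $\|y\|=\ve$ and $\|y\|_1\le1$. Let $X=S(0,W)$, $Y=S(y,W)$ and $\rho=Y-X$. We work on
the event $\{\sup_{s\le t}|W_s|\le t^{1/3}\}$, which has probability at least $3/4$.
In the notation of the Appendix, $\nm{O(W)}_\sigma\le Ct^{1/12}\le1$. So
Proposition \ref{bil} gives
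\begin{equation}\label{lb1}
\nm X_\sigma\le2,\qquad\nm Y_1\le4,\qquad\nm\rho_0\le2\ve.
\end{equation}

We first bound $\|\rho_t\|$ from below by the Dirichlet quotient argument of \cite{BT}.
We have $\dot\rho=\nu\Delta\rho+\mathcal R$, where $\mathcal R=B(Y,\rho)+B(\rho,X)$
satisfies $\|\mathcal R\|\le C\|\nabla\rho\|$ by \eqref{lb1}. As long as $\rho\ne0$, the
quotient $q=\|\nabla\rho\|^2/\|\rho\|^2$ obeys
$$\tfrac12\dot q\,\|\rho\|^2=-\nu\|(\Delta+q)\rho\|^2-\ip{\mathcal R}{(\Delta+q)\rho}
\le\frac{\|\mathcal R\|^2}{4\nu}\le Cq\|\rho\|^2.$$
Hence $q\le Ck^2$, and $\frac{\dd}{\dd s}\log\|\rho\|\ge-\nu q-C\sqrt q\ge-C_0k^2$, with
$C_0$ independent of $k$ and $t$. In particular $\rho$ does not vanish. Choosing
$k=\lfloor\sigma/(8C_0t)\rfloor$, we get
\begin{equation}\label{lb2}
\|\rho_t\|\ge\ve\,\e^{-C_0tk^2}\ge\ve^{3/2}.
\end{equation}

Next we bound the low frequencies of $\rho_t$. Let $\bar\rho$ solve the linear equation
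$$\bar\rho_s=\e^{\nu s\Delta}y+\cB(X,\bar\rho)_s+\cB(\bar\rho,X)_s.$$
The function $\rho$ solves the same equation with the additional term $\cB(\rho,\rho)$.
For small $t$, Proposition \ref{bil} and \eqref{lb1} give
$\nm{\bar\rho}_{-\sigma}\le2\ve\e^{-\sigma k}$ and $\nm{\rho-\bar\rho}_0\le\ve^2$.
Since $\e^{-\sigma k/2}=\ve^2$, it follows that
$\|\pi_{k/2}\rho_t\|\le2\ve^3+\ve^2\le2\ve^2$.

Let $A=\{z\in\HH:\|(I-\pi_{k/2})z\|\le2\ve^2\}$. By \eqref{lb1}, $X_t\in A$. By \eqref{lb2},
$$\|(I-\pi_{k/2})Y_t\|\ge\ve^{3/2}-4\ve^2>2\ve^2,$$
so $Y_t\notin A$. Thus $P_t(0,A)\ge3/4$ and $P_t(y,A)\le1/4$. Pinsker's inequality gives
$$\Ent(P_t(0,\cdot)|P_t(y,\cdot))\ge\tfrac12=\tfrac12\e^{\sigma k/2}\|y\|^2.$$
Since $\sigma k\ge c\,t^{-1}\log^2t$, Theorem \ref{T2} follows.

\section{Entropy-cost inequality}

Assume (1) of Theorem \ref{T1}, and let $\mu$ be the unique invariant probability measure
of $P_t$ \cite{HM06}. Let $\mathbb W_1$ be the $L^1$-Wasserstein distance on $\HH$.
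By \cite{HM06,HM08}, for every small $\beta>0$ there are $C_\beta,\gamma>0$ such that
$\mu(\e^{\beta\|\cdot\|^2})\le C_\beta$ and, for $t\ge0$ and $x\in\HH$,
\begin{equation}\label{HMgap}
P_t\big(\e^{\beta\|\cdot\|^2}\big)(x)\le C_\beta\e^{\beta\|x\|^2},\qquad
\mathbb W_1(P_t(x,\cdot),\mu)\le C_\beta\e^{\beta\|x\|^2-\gamma t}.
\end{equation}
(The distance used in \cite{HM08} dominates $\mathbb W_1$.) Because the power $3/2$ in $U$
is less than $2$, these bounds can be combined with Theorem \ref{T1}.

\begin{thm}
For probability measures $\mu_1,\mu_2$ on $\HH$, any coupling $\Pi$ of them, and $t>0$,
\begin{equation}\label{EC}
\Ent(\mu_1P_t|\mu_2P_t)\le\e^{C\Theta(t)}\int\|x-y\|^2\,
\e^{C(\|x\|^{3/2}+\|y\|^{3/2})}\,\Pi(\dd x,\dd y).
\end{equation}
Moreover, for every $\beta>0$ there are $C_\beta,\gamma'>0$ such that
$$\Ent(P_t(x,\cdot)|\mu)\le C_\beta\exp\big[C\Theta(t)+\beta\|x\|^2-\gamma't\big],
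\qquad t>0,\ x\in\HH.$$
\end{thm}

\begin{proof}
Integrate \eqref{LH} against $\Pi$ and use Jensen's inequality
$\mu_2(\log P_tf)\le\log\mu_2(P_tf)$. Then \eqref{EC} follows from \eqref{dual}.
For the second assertion we may take $\beta$ small. The integrand in \eqref{EC} is at most
$$C_\beta\|x-y\|^{1/2}\big(\e^{\beta\|x\|^2}+\e^{\beta\|y\|^2}\big)^{1/2}.$$
Apply \eqref{EC} at time $s=\min\{t,1\}$ to $\mu_1=P_{t-s}(x,\cdot)$ and $\mu_2=\mu$, with
$\Pi$ optimal for $\mathbb W_1$. The Cauchy--Schwarz inequality and \eqref{HMgap} give the
result with $\gamma'=\gamma/2$.
\end{proof}

\section{Appendix}

We prove here the estimates for \eqref{NS} used above. They are of a standard kind; see
\cite{HM06,KS} for the energy bounds and \cite{FT} for the analytic norms.

\begin{prp}\label{energy}
Let $X=S(x,W)$ and
$\cE=\sup_{s\le1}\{\|X_s\|^2+\nu\int_0^s\|\nabla X_r\|^2\dd r\}$. There is $\eta>0$ such that
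\begin{equation}\label{expmom}
\E\e^{\eta\cE}\le C\e^{\eta\|x\|^2}.
\end{equation}
Moreover, for all $x,y\in\HH$ and every path $\omega$,
\begin{equation}\label{lip}
\|S_t(y,\omega)-S_t(x,\omega)\|\le\|y-x\|
\exp\Big[C\int_0^t\|\nabla S_s(x,\omega)\|^{4/3}\dd s\Big].
\end{equation}
\end{prp}

\begin{proof}
Let $q=\sum_i\|g_i\|^2$ and $\eta=\nu/(4q)$. By It\^o's formula,
$$\|X_s\|^2+2\nu\int_0^s\|\nabla X_r\|^2\dd r=\|x\|^2+qs+M_s,$$
where $M$ is a local martingale with
$\langle M\rangle_s\le4q\int_0^s\|\nabla X_r\|^2\dd r$. So
$\cE\le\|x\|^2+q+\sup_s(M_s-\eta\langle M\rangle_s)$. The last supremum exceeds $r$ with
probability at most $\e^{-2\eta r}$, which gives \eqref{expmom}.

The difference $\rho$ of two solutions $Y,X$ with the same noise satisfies
$\dot\rho=\nu\Delta\rho+B(Y,\rho)+B(\rho,X)$. We have $\ip{B(Y,\rho)}\rho=0$, and by the
Sobolev and Ladyzhenskaya inequalities,
$$|\ip{B(\rho,X)}\rho|\le C\|\nabla X\|\|\rho\|^{3/2}\|\nabla\rho\|^{1/2}
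\le\nu\|\nabla\rho\|^2+C\|\nabla X\|^{4/3}\|\rho\|^2.$$
Gronwall's lemma gives \eqref{lip}.
\end{proof}

The mild form of \eqref{NS} is
\begin{equation}\label{mild}
u_s=\e^{\nu s\Delta}x+O(\omega)_s+\cB(u,u)_s,\qquad
\cB(u,v)_s=\int_0^s\e^{\nu(s-r)\Delta}B(u_r,v_r)\,\dd r.
\end{equation}
Here $O(\omega)_s=Q\omega_s+\nu\int_0^s\Delta\e^{\nu(s-r)\Delta}Q\omega_r\,\dd r$ satisfies
$\|O(\omega)_s\|_\sigma\le C\e^{r_0\sigma}\|\omega\|_\infty$ for $\sigma\ge0$. For
continuous $\HH$-valued functions on $[0,t]$, $t\le1$, put
$\nm u_\sigma=\sup_{s\le t}\|u_s\|_{\sigma(s)}$. The weight $\sigma(s)$ is either a constant
or $\sqrt s$. Complex values are allowed.

\begin{prp}\label{bil}
Uniformly over these weights with $\sigma\ge0$,
$$\nm{\cB(u,v)}_\sigma\le Ct^{2/5}\nm u_\sigma\nm v_\sigma.$$
For constant $\sigma\ge0$, also
$$\nm{\cB(u,v)}_{-\sigma}+\nm{\cB(v,u)}_{-\sigma}\le Ct^{2/5}\nm u_\sigma\nm v_{-\sigma}.$$
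There is $c_0>0$ such that, if $\sigma\ge0$,
$\nm{\e^{\nu s\Delta}x+O(\omega)}_\sigma\le M$ and $t^{2/5}M\le c_0$, then \eqref{mild} has
a solution with $\nm u_\sigma\le2M$. It depends holomorphically on $\omega$, and equals
$S(x,\omega)$ for real data. The same holds for the Galerkin system, with $\pi_Lx$ and
$\pi_L\cB$ in place of $x$ and $\cB$.
\end{prp}

\begin{proof}
The $k$-th Fourier coefficient of $B(u,v)$ has modulus at most
$$|k|\sum_{j+j'=k}|j|^{-1}|\hat u_j||\hat v_{j'}|.$$
Since $(|j|^{-1})\in\ell^{12/5}$, we have $(|j|^{-1}\hat u_j)\in\ell^{12/11}$. By Young's
inequality the convolution lies in $\ell^{12/5}$. Since $(|k|^{-1/5})\in\ell^{12}$,
H\"older's inequality gives
\begin{equation}\label{Bneg}
\|(-\Delta)^{-3/5}B(u,v)\|\le C\|u\|\|v\|.
\end{equation}
Only moduli of coefficients were used. So the weighted versions follow from
$|k|\le|j|+|j'|$ and $-|k|\le|j|-|j'|$, and from the latter with $j,j'$ exchanged.
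Now use $|k|^{6/5}\e^{-\nu s|k|^2/2}\le Cs^{-3/5}$ and integrate in time. For the weight
$\sqrt s$, use in addition $(\sqrt s-\sqrt r)|k|\le\nu(s-r)|k|^2/2+1/(2\nu)$.

The remaining assertions follow from the contraction principle in the ball of radius $2M$.
The Picard iterates are polynomials in $\omega$ and converge uniformly. The estimate with
$\sigma=0$ gives uniqueness among continuous $\HH$-valued solutions.
\end{proof}

\begin{prp}\label{short}
Let $N$ be large, and let $L,T,\tau,\alpha$ be as in Section 3.

$(1)$ If $\|x\|,\|y\|\le4N^{3/4}$ and $\|\omega\|_\infty\le1$ on $[0,\tau]$, then
$\|S_\tau(x,\omega)\|_{1/N}\le N$ and
$$\|S_\tau(y,\omega)-S_\tau(x,\omega)\|\le\|\pi_N(y-x)\|+2\alpha\|y-x\|.$$

$(2)$ Let $\|x\|_{1/N}\le N$, and let $\cA_\omega$ be the derivative in $\omega$ of the
Galerkin solution at time $T$, started at $\pi_Lx$. On $\{\|\omega\|_\infty\le2\}$, the map
$\omega\mapsto\cA_\omega$ has supremum and Lipschitz constant at most $CN$, paths being
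measured by $\|\cdot\|_\infty$. If $\|\omega\|_\infty\le2$, $\|v\|_\infty\le1$ and
$\|y-x\|\le1$, then
\begin{multline*}
\|S_T(y,\omega+v)-S_T(x,\omega)-\e^{\nu T\Delta}(y-x)-\cA_\omega v\|\\
\le N^{-1}\|y-x\|+CN\big(\e^{-N^2}\|v\|_\infty+\|v\|_\infty^2\big).
\end{multline*}
\end{prp}

\begin{proof}
Suppose that two solutions $X,Y$ with the same noise are bounded by $M$ in $\HH$ on
$[0,t]$, and that $t^{2/5}M$ is small. Their difference satisfies
$\rho_s=\e^{\nu s\Delta}\rho_0+\cB(Y,\rho)_s+\cB(\rho,X)_s$. Hence
\begin{equation}\label{diff}
\nm\rho_0\le2\|\rho_0\|,\qquad\|\rho_t-\e^{\nu t\Delta}\rho_0\|\le Ct^{2/5}M\|\rho_0\|.
\end{equation}

(1) We have $\|\e^{\nu s\Delta}x\|_{\sqrt s}\le C\|x\|$ and
$\tau^{2/5}N^{3/4}\le CN^{-1/20}$. So Proposition \ref{bil} bounds both solutions by
$CN^{3/4}$ in the norm with weight $\sqrt s$. Since $\sqrt\tau\ge1/N$, the first assertion
follows. The second follows from \eqref{diff} and $\e^{-\nu\tau N^2}\le\alpha$.

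(2) For complex paths with $\|\omega\|_\infty<4$, Proposition \ref{bil} with $\sigma=1/N$
and $M=2N$ gives the full solution $u$ and the Galerkin solution $u^L$. Both are holomorphic
in $\omega$ and bounded by $4N$ in $\nm\cdot_{1/N}$. From
$$u-u^L=(I-\pi_L)u+\pi_L\{\cB(u,u)-\cB(u^L,u^L)\}$$
we get $\nm{u-u^L}_0\le8N\e^{-N^2}$. By Cauchy's estimates on $\{\|\omega\|_\infty\le3\}$,
the first two derivatives of $u_T$ and $u^L_T$ are bounded by $CN$, and the first derivative
of $u_T-u^L_T$ is bounded by $CN\e^{-N^2}$. This proves the assertions on $\cA_\omega$.
By Taylor's formula it also gives
$$\|S_T(x,\omega+v)-S_T(x,\omega)-\cA_\omega v\|
\le CN\big(\e^{-N^2}\|v\|_\infty+\|v\|_\infty^2\big).$$
Finally, apply \eqref{diff} with the noise $\omega+v$, noting that $CT^{2/5}N\le N^{-1}$.
\end{proof}

\end{document}
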